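# A Switching Lemma for Boolean Functions of Low Degree

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that Boolean functions of real degree $k$ satisfy the same switching lemma as $k$-DNFs. After a random restriction that leaves each variable unset with probability $p$, such a function has decision tree depth at least $t$ with probability at most $O(pk)^t$. In Rossman's terminology, degree $k$ implies criticality $O(k)$. This is optimal, and it yields decision trees of size $O(2^{n(1-1/O(k))})$.

Rossman asked whether a switching lemma for degree always implies one for decision tree depth, up to a constant factor in the parameter. We show that it does not: the loss can be $\Omega(n^{1/4})$. We also prove that approximate degree $k$ implies criticality $O(k^{3/2})$.

The upper bounds rest on a new inequality for the higher derivatives of a bounded polynomial inside an arbitrary subset of the cube.

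## 1 Introduction

Random restrictions are among the few general tools for simplifying Boolean functions. Let $\mathcal R_p$ be the distribution on restrictions that independently leaves each variable unset with probability $p$ and otherwise sets it to a uniform bit. Håstad's Switching Lemma [7] says that a $k$-DNF, restricted by $\rho\sim\mathcal R_p$, has decision tree depth at least $t$ with probability at most $(5pk)^t$. Writing $D$ for decision tree depth, Rossman [14] defined the *criticality* of a function $f$ as the least $\lambda\ge1$ such that

$$\Pr_{\rho\sim\mathcal R_p}[D(f|_\rho)\ge t]\le(p\lambda)^t\qquad\text{for all }p\in[0,1]\text{ and all integers }t\ge1.$$

This one parameter bounds the decision tree size of $f$, its correlation with parity, and its Fourier tails. Following the multi-switching lemmas of Impagliazzo, Matthews and Paturi [9] and Håstad [8], tight bounds on criticality were obtained for bounded-depth circuits and formulas [13, 14, 6].

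Those proofs work with the gates of a circuit. Can a switching lemma be obtained from algebraic or Fourier-analytic information alone? Define *degree-criticality* by replacing $D$ with real degree in the display above. Since $\deg(g)\le D(g)$, degree-criticality is at most criticality. By the work of Linial, Mansour and Nisan [10] and Tal [15, 16], it is essentially the scale on which the Fourier tails of $f$ decay exponentially. Rossman [14] asked whether degree-criticality $\lambda$ implies criticality $O(\lambda)$.

The most basic functions of degree-criticality $O(k)$ are the Boolean functions of degree $k$, and the question has been open even for them. Håstad's lemma does not settle this case, since such a function can require width $k^{1.58}$ both as a DNF and as a CNF [12]. Its decision tree depth can be $k^{2-o(1)}$ [4]. The bound $D(f)\le2\deg(f)^3$ [12, 11] gives criticality $O(k^3)$. Combining it with the shrinkage of degree under restrictions gives $O(k^2)$, as we explain in Section 3. We know of no better bound in the literature.

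Switching lemmas have been proved under some related hypotheses. Gopalan, Servedio, Tal and Wigderson [5] give one for functions of low sensitivity, but sensitivity can be polynomially larger than degree. Agarwal and Ben-David [2] and Wang [17] treat quantum query algorithms and bounded polynomials. In their settings the restricted function is partial or real-valued, and a shallow tree can only be expected to approximate it. Criticality asks for exact computation on the whole subcube.

We determine the criticality of degree $k$ functions up to a constant factor, and we answer Rossman's general question.

### 1.1 Our Results and Techniques

The main theorem says that degree can replace width in the Switching Lemma.

**Theorem 1.1.** *Let $f:\{0,1\}^n\to\{0,1\}$ have degree at most $k$, where $k\ge1$. For all $p\in[0,1]$ and all integers $t\ge1$,*

$$\Pr_{\rho\sim\mathcal R_p}[D(f|_\rho)\ge t]\le(2^{24}pk)^t.$$

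The parity of $k$ variables shows that this is tight apart from the constant, which we have not optimized. One consequence is a bound on decision tree size with the savings known for $k$-DNFs.

**Corollary 1.2.** *Every Boolean function of degree $k\ge1$ in $n$ variables has a decision tree with at most $8\cdot2^{n(1-2^{-26}/k)}$ leaves.*

Theorem 1.1 cannot be deduced from degree-criticality alone, because the answer to Rossman's question is negative.

**Theorem 1.3.** *For infinitely many $n$ there is a Boolean function in $n$ variables with degree-criticality at most $20$ and criticality $\Omega(n^{1/4})$.*

Our method also applies when $f$ is only approximated pointwise by a polynomial.

**Theorem 1.4.** *Every Boolean function of approximate degree $k\ge1$ has criticality $O(k^{3/2})$.*

For comparison, the bound $D(f)=O(k^4)$ of [1] together with degree shrinkage gives $O(k^3)$. We do not know whether the exponent in Theorem 1.4 can be lowered to $1$.

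Both upper bounds come from the following inequality, proved in Section 3.2. Here $\Delta_Mh$ is the iterated difference of $h$ in the directions of $M$, and $x\oplus y$ is the set of coordinates on which $x$ and $y$ differ.

**Lemma 1.5** (Face Inequality). *Let $h:\{0,1\}^n\to[-1,1]$ have degree at most $K$, and let $1\le d\le K$. For every $S\subseteq\{0,1\}^n$,*

$$\sum_{\substack{x,y\in S\\|x\oplus y|=d}}\big(\Delta_{x\oplus y}h(x)\big)^2\le\Big(500\,(K/d)^{3/2}\Big)^d\,|S|.$$

For $d=1$ and Boolean $h$, a stronger bound follows from the theorem of Aaronson, Ben-David, Kothari, Rao and Tal [1] that spectral sensitivity is at most degree. For general $d$, treating each $x$ separately gives the exponent $2$ in place of $3/2$. The exponent $3/2$ is exactly what Theorem 1.1 requires.

## 2 Notation

A Boolean function takes values in $\{0,1\}$. The *degree* of $h:\{0,1\}^n\to\mathbb R$ is the degree of its multilinear polynomial. We write $h=\sum_T\hat h(T)\chi_T$, where $\chi_T(x)=(-1)^{\sum_{i\in T}x_i}$. The *approximate degree* of $f$ is the least degree of a polynomial within $1/3$ of $f$ at every input. We use $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix.

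For $U\subseteq[n]$, let $x\oplus U$ be $x$ with the coordinates in $U$ flipped. Define

$$\Delta_Mh(x)=\sum_{U\subseteq M}(-1)^{|M|-|U|}h(x\oplus U).$$

Möbius inversion gives

$$h(x\oplus U)=\sum_{B\subseteq U}\Delta_Bh(x).\tag{1}$$

A *$d$-face* with free set $M$, where $|M|=d$, is a subcube $\{x\oplus U:U\subseteq M\}$. The value $|\Delta_Mf|$ is the same at all of its points, and equals the absolute value of the coefficient of $\prod_{i\in M}x_i$ in the restriction of $f$ to the face. We call the face *full* for $f$ if this value is nonzero. For Boolean $f$ the value is an integer, so it is at least $1$ on a full face.

A restriction is an element $\rho\in\{0,1,*\}^n$, and $f|_\rho$ is the function it induces on the unset variables. Applying $\mathcal R_p$ and then $\mathcal R_q$ is the same as applying $\mathcal R_{pq}$. A family of restrictions is *closed* if setting an unset variable of a member, to either value, always gives another member.

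**Definition 2.1.** For an integer $\ell\ge0$, let $D_\ell(f)$ be the least depth of a decision tree such that the restriction of $f$ to each leaf has degree at most $\ell$. In particular, $D_0(f)=D(f)$.

Midrijānis [11] proved that $D(f)\le\mathrm{bs}(f)\deg(f)$ for every Boolean $f$, where $\mathrm{bs}$ is block sensitivity. Nisan and Szegedy [12] proved that $\mathrm{bs}(f)\le2\deg(f)^2$. Applying these bounds at each leaf gives

$$D(f)\le D_\ell(f)+2\ell^3.\tag{2}$$

## 3 Main Argument

Fix $t$, and suppose that we want depth below $t$ with failure probability about $2^{-t}$. If $t<k$, a restriction of rate about $t/k$ lowers the degree to $t$, except with probability $2^{-t}$. The remaining function has depth $O(t^3)$, and a further restriction of rate about $1/t^2$ shrinks its tree to depth $t$. The total rate is about $1/(kt)$. For $t\ge k$, shrinking the tree of depth $O(k^3)$ directly requires rate about $t/k^3$. Together these give criticality $O(k^2)$.

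To do better, we must handle a function of degree $t$ at rate about $1/t$. As in the multi-switching lemmas of [9, 8], we allow a short tree of queries that only simplifies the function. We repeatedly query all variables of a monomial of maximum degree, following Nisan and Smolensky (see [3]) and Midrijānis [11]. We stop when the degree falls to $\ell\approx t^{1/3}$, at which point (2) finishes the computation.

The difficulty is that the monomials met along a path are dependent. Once we condition on the earlier ones, the restriction is confined to a part of the cube over which we have no control. This is why we need to count full faces inside arbitrary sets. A bound of the form $O(K/d)^{\gamma d}|S|$ lets us pass from degree $t$ to degree $\ell$ at rate about $(\ell/t)^\gamma=t^{-2\gamma/3}$. Lemma 1.5 provides $\gamma=3/2$, and so the rate is about $1/t$.

**Definition 3.1.** Let $\ell\ge0$ be an integer and let $\beta\ge1$. A Boolean function is *$(\ell,\beta)$-thin* if, for every $d>\ell$, every set $S\subseteq\{0,1\}^n$ contains at most $\beta^d|S|$ full $d$-faces.

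Every restriction of an $(\ell,\beta)$-thin function is $(\ell,\beta)$-thin, since $S$ may be chosen inside a subcube. The next lemma is proved in Section 3.1.

**Lemma 3.2** (Switching for Thin Functions). *If $f$ is $(\ell,\beta)$-thin, then for all $p$ and all integers $t\ge1$,*

$$\Pr_{\rho\sim\mathcal R_p}[D_\ell(f|_\rho)\ge t]\le(16p\beta)^t.$$

We first combine it with the Face Inequality.

**Lemma 3.3** (Degree Reduction). *Let $f$ be Boolean of degree at most $K$. For all $p$ and all integers $\ell\ge0$ and $t\ge1$,*

$$\Pr_{\rho\sim\mathcal R_p}[D_\ell(f|_\rho)\ge t]\le\left(4000\,p\Big(\frac K{\ell+1}\Big)^{3/2}\right)^t.$$

*Proof.* If $\ell\ge K$, the probability is zero, so assume $\ell<K$. There are no full $d$-faces with $d>K$. For $\ell<d\le K$, a full $d$-face inside $S$ has $2^d$ ordered pairs of opposite points. Each pair determines the face and contributes at least $1$ to the sum in Lemma 1.5. Hence $S$ contains at most $(250(K/d)^{3/2})^d|S|$ full $d$-faces. So $f$ is $(\ell,\beta)$-thin with $\beta=250(K/(\ell+1))^{3/2}$, and Lemma 3.2 applies. □

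This already suffices when $t$ is at least the degree.

**Lemma 3.4.** *Let $f$ be Boolean of degree at most $K$, let $t\ge K\ge1$ be integers, and let $p\le2^{-15}/K$. Then $\Pr_{\rho\sim\mathcal R_p}[D(f|_\rho)\ge t]\le2^{-t}$.*

*Proof.* Let $\ell=\lfloor(t/4)^{1/3}\rfloor$. Then $2\ell^3\le t/2$, so by (2) the event $D(f|_\rho)\ge t$ implies $D_\ell(f|_\rho)\ge\lceil t/2\rceil$. Moreover, $(\ell+1)^{3/2}\ge\sqrt t/2\ge\sqrt K/2$. By Lemma 3.3 the probability is at most

$$(8000pK)^{\lceil t/2\rceil}\le4^{-t/2}.\qquad\square$$

We need two known estimates, and include their short proofs. The first is essentially due to Tal [15].

**Lemma 3.5.** *Let $f$ be Boolean of degree at most $k$, and let $\mathbf E[f]$ be its mean on uniform inputs. For every $j\ge1$,*

$$\Pr_{\rho\sim\mathcal R_p}[\deg(f|_\rho)=j]\le\binom kj(4p)^j\,\mathbf E[f].$$

*Proof.* A Boolean function of degree $j$ has a monomial of degree $j$ with a nonzero integer coefficient. The corresponding Fourier coefficient has magnitude at least $2^{-j}$. If $L$ is the set of unset variables, then

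$$\mathbf E_\rho\sum_{|M|=j}\widehat{f|_\rho}(M)^2=\sum_T\hat f(T)^2\Pr[\,|T\cap L|=j\,]\le\binom kjp^j\,\mathbf E[f^2].$$

The lemma follows from Markov's inequality and $f^2=f$. □

The second estimate is the shrinkage of decision trees. Both it and the way we use it, to pass from one value of $p$ to all smaller values, follow Rossman [13, 14].

**Lemma 3.6.** *If $D(g)=s$, then $\Pr_{\rho\sim\mathcal R_q}[D(g|_\rho)\ge t]\le\binom st(2q)^t$ for all $t\ge1$.*

*Proof.* Fix a tree of depth $s$ for $g$ that repeats no variable on a path. Let $x$ be a uniformly random completion of $\rho$, and let $E$ be the event that the tree, on input $x$, reads at least $t$ variables left unset by $\rho$. Since $x$ is independent of the set of unset variables, $\Pr[E]\le\binom stq^t$.

If $D(g|_\rho)\ge t$, some path consistent with $\rho$ reads at least $t$ unset variables. The completion agrees with that path on the first $t$ of them with probability $2^{-t}$. Thus $\Pr[E]\ge2^{-t}\Pr[D(g|_\rho)\ge t]$. □

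*Proof of Theorem 1.1.* Let $p_0=2^{-21}/k$. We first show that

$$\Pr_{\rho\sim\mathcal R_{p_0}}[D(f|_\rho)\ge t]\le2^{1-t}\qquad\text{for all }t\ge1.\tag{3}$$

For $t\ge k$ this follows from Lemma 3.4 with $K=k$.

For $t<k$, write $p_0=p_1p_2$ with $p_1=t/(64k)$ and $p_2=2^{-15}/t$. By Lemma 3.5 and the bound $\binom kj\le(ek/j)^j$,

$$\Pr_{\rho_1\sim\mathcal R_{p_1}}[\deg(f|_{\rho_1})>t]\le\sum_{j>t}\Big(\frac{et}{16j}\Big)^j\le\sum_{j>t}4^{-j}\le2^{-t}.$$

When $\deg(f|_{\rho_1})\le t$, apply Lemma 3.4 with $K=t$. A further restriction from $\mathcal R_{p_2}$ leaves depth at least $t$ with probability at most $2^{-t}$. This proves (3).

The theorem is trivial for $p>p_0$. For $p\le p_0$, let $q=p/p_0$ and apply $\mathcal R_{p_0}$ followed by $\mathcal R_q$. By (3), Lemma 3.6 and the identity $\sum_{s\ge t}\binom st2^{-s}=2$,

$$\Pr_{\rho\sim\mathcal R_p}[D(f|_\rho)\ge t]\le\sum_{s\ge t}2^{1-s}\binom st(2q)^t=4(2q)^t\le(8q)^t=(2^{24}pk)^t.\qquad\square$$

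*Proof of Theorem 1.4.* Let $g$ have degree $k$ and be within $1/3$ of $f$. Then $(3g+1)/5$ takes values in $[0,1]$ and is within $2/5$ of $f$. Fix $d\ge1$, and compose this function with the polynomial in $y$ that gives the probability that a majority of $O(d)$ coins of bias $y$ land heads. By the Chernoff bound, we obtain $h:\{0,1\}^n\to[0,1]$ with $|h-f|\le2^{-d-1}$ and degree at most $K=ckd$, where $c$ is an absolute positive integer.

On a $d$-face with free set $M$ that is full for $f$, we have $|\Delta_Mh|\ge1-2^d2^{-d-1}=1/2$. By Lemma 1.5, the number of such faces inside $S$ is at most

$$4\cdot2^{-d}\big(500(ck)^{3/2}\big)^d|S|\le\big(1000(ck)^{3/2}\big)^d|S|.$$

This holds for every $d\ge1$, so $f$ is $(0,1000(ck)^{3/2})$-thin. Apply Lemma 3.2 with $\ell=0$. □

### 3.1 Switching for Thin Functions

**Lemma** (Lemma 3.2, restated). *If $f$ is $(\ell,\beta)$-thin, then for all $p$ and all integers $t\ge1$, $\Pr_{\rho\sim\mathcal R_p}[D_\ell(f|_\rho)\ge t]\le(16p\beta)^t$.*

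We use Håstad's method of proving the bound conditioned on an arbitrary closed family [7, 8]; see also [6]. It applies here because a monomial of maximum degree survives every assignment to the other variables.

*Proof.* Let $\alpha=16p\beta$. We may assume $0<\alpha<1$, and so $p<1/2$. Write $\mu$ for the probability measure of $\mathcal R_p$ on whichever set of variables is under discussion. We prove by induction on $n$ that, for every $(\ell,\beta)$-thin $f$ in $n$ variables, every closed family $\mathcal K$ and every integer $t$,

$$\mu\{\rho\in\mathcal K:D_\ell(f|_\rho)\ge t\}\le\alpha^t\mu(\mathcal K).\tag{4}$$

This is trivial if $t\le0$ or $n=0$, so let $t,n\ge1$.

For $M\subseteq[n]$ and a restriction $\sigma$ of the variables outside $M$, let $(\sigma,*^M)$ be the restriction that extends $\sigma$ by leaving $M$ unset. Let $\mathcal K_M$ consist of those $\sigma$ for which

1. $(\sigma,*^M)\in\mathcal K$, and
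2. every face with free set $M$ that is consistent with $\sigma$ is full.

Both conditions survive setting more variables of $\sigma$, so $\mathcal K_M$ is closed. We claim that for every $d>\ell$,

$$\sum_{|M|=d}p^d\mu(\mathcal K_M)\le(4p\beta)^d\mu(\mathcal K).\tag{5}$$

To see this, group the pairs $(M,\sigma)$ with $|M|=d$ and $\sigma\in\mathcal K_M$ according to the set $R$ of variables that $\sigma$ leaves unset. Let $S_R\subseteq\{0,1\}^n$ be obtained by taking the members of $\mathcal K$ whose unset variables are exactly $R$ and replacing their stars by zeros. With $q=(1-p)/2\ge1/4$, we have

$$\mu(\mathcal K)=\sum_R|S_R|\,p^{|R|}q^{n-|R|}.$$

To a pair $(M,\sigma)$ in the group of $R$, associate the face with free set $M$ that is zero on $R$ and agrees with $\sigma$ elsewhere. This face is full by condition 2. It lies inside $S_R$ by condition 1 and the closedness of $\mathcal K$. Distinct pairs in the group give distinct faces, so the group has at most $\beta^d|S_R|$ members. Each member contributes $(p/q)^dp^{|R|}q^{n-|R|}$ to the left side of (5). Summing over $R$ proves the claim.

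Now suppose that $\rho\in\mathcal K$ and $D_\ell(f|_\rho)\ge t$. Then $f|_\rho$ has some degree $d>\ell$. Let $M$ be the variable set of one of its monomials of degree $d$, and write $\rho=(\sigma,*^M)$. No monomial of $f|_\rho$ properly contains $M$, so setting the other variables does not change the coefficient of this monomial. Hence $\sigma\in\mathcal K_M$.

A tree may begin by querying all of $M$, so some assignment $\pi\in\{0,1\}^M$ satisfies $D_\ell((f|_\pi)|_\sigma)\ge t-d$. The function $f|_\pi$ is $(\ell,\beta)$-thin and has fewer than $n$ variables. Take a union bound over $d$, $M$ and $\pi$, and apply the induction hypothesis to $f|_\pi$ and $\mathcal K_M$. By (5), the left side of (4) is at most

$$\sum_{d>\ell}\sum_{|M|=d}p^d\,2^d\alpha^{t-d}\mu(\mathcal K_M)\le\alpha^t\mu(\mathcal K)\sum_{d\ge1}\Big(\frac{8p\beta}\alpha\Big)^d=\alpha^t\mu(\mathcal K).$$

This proves (4). The lemma is the case in which $\mathcal K$ contains all restrictions. □

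### 3.2 Face Inequality

**Lemma** (Lemma 1.5, Face Inequality, restated). *Let $h:\{0,1\}^n\to[-1,1]$ have degree at most $K$, and let $1\le d\le K$. For every $S\subseteq\{0,1\}^n$,*

$$\sum_{\substack{x,y\in S\\|x\oplus y|=d}}\big(\Delta_{x\oplus y}h(x)\big)^2\le\Big(500\,(K/d)^{3/2}\Big)^d\,|S|.$$

Let $\kappa=K/d\ge1$. For $j\ge0$, define a matrix indexed by the points of the cube by

$$A_j(x,y)=\begin{cases}\Delta_{x\oplus y}h(x)&\text{if }|x\oplus y|=j,\\0&\text{otherwise.}\end{cases}$$

We must bound $\sum_{x,y\in S}A_d(x,y)^2$, and we treat the two factors of the square differently. One is controlled by the operator norm of $A_d$, which is $O(\kappa)^d$. We express the other through inner products of vectors that depend only on $x$ with vectors that depend only on $y$. Every point of the face between $x$ and $y$ is within distance $d/2$ of one of them. The vectors therefore involve only derivatives of order at most $d/2$, and their lengths are $O(\kappa)^{d/2}$.

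**Lemma 3.7.** *For every $j\ge0$, $\|A_j\|\le e^d(6\kappa)^j$.*

*Proof.* Let

$$Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad Y=\begin{pmatrix}0&-\mathrm i\\\mathrm i&0\end{pmatrix},$$

and let $Z_i$ and $Y_i$ denote these matrices acting on the $i$th factor of $(\mathbb C^2)^{\otimes n}$. Define

$$P(a,b)=\sum_T\hat h(T)\prod_{i\in T}(aZ_i+bY_i).$$

This is a matrix polynomial of total degree at most $K$.

If $a$ and $b$ are real and $a^2+b^2\le1$, then $aZ+bY$ is Hermitian with eigenvalues in $[-1,1]$. Diagonalize it in every factor. The eigenvalues of $P(a,b)$ are then values of the multilinear polynomial $\sum_T\hat h(T)\prod_{i\in T}\xi_i$ at points $\xi\in[-1,1]^n$. Each such value is a convex combination of values of $h$, so $\|P(a,b)\|\le1$.

It follows that

$$G(\varphi,\theta)=P(\cos\varphi\cos\theta,\ \cos\varphi\sin\theta)$$

has norm at most $1$ for real arguments. It is a trigonometric polynomial of degree at most $K$ in each variable. By the maximum principle, a scalar trigonometric polynomial $F$ of degree at most $K$ satisfies $|F(\zeta)|\le e^{K|\operatorname{Im}\zeta|}\sup_{\mathbb R}|F|$. Apply this to $u^*Gv$ for unit vectors $u$ and $v$, one variable at a time. For all complex $\varphi$ and $\theta$ we get

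$$\|G(\varphi,\theta)\|\le e^{K(|\operatorname{Im}\varphi|+|\operatorname{Im}\theta|)}.$$

Given a complex $b$ with $|b|\le1/2$, take $\theta=\arctan b$ and $\varphi=\arcsin(\mathrm ib)$, using principal branches. Then $\cos\varphi=\sqrt{1+b^2}=1/\cos\theta$, so $G(\varphi,\theta)=P(1,b)$. The power series of $\arctan$ and $\arcsin$ give $|\theta|,|\varphi|\le|b|/(1-|b|^2)\le\frac32|b|$. Therefore

$$\|P(1,b)\|\le e^{3K|b|}\qquad\text{for }|b|\le1/2.\tag{6}$$

Now set $b=-2\mathrm iz$. In row $c\in\{0,1\}$, the matrix $Z+bY$ has diagonal entry $(-1)^c$ and off-diagonal entry $-2z(-1)^c$. So the $(x,x\oplus M)$ entry of $\prod_{i\in T}(Z_i+bY_i)$ is $(-2z)^{|M|}\chi_T(x)$ if $M\subseteq T$, and is zero otherwise. In both cases it equals $z^{|M|}\Delta_M\chi_T(x)$. By linearity,

$$P(1,-2\mathrm iz)=\sum_jz^jA_j.$$

On the circle $|z|=1/(6\kappa)$ we have $|b|\le1/3$, and (6) bounds the norm of this sum by $e^{K/\kappa}=e^d$. Cauchy's formula for the coefficient of $z^j$ completes the proof. □

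*Proof of Lemma 1.5.* Let $M=x\oplus y$ have size $d$. In the definition of $\Delta_Mh(x)$, expand each term $h(x\oplus U)$ with $|U|\le d/2$ around $x$, using (1). Each remaining term equals $h(y\oplus U')$, where $U'=M\setminus U$ has size less than $d/2$. Expand these terms around $y$. This gives

$$A_d(x,y)=\sum_{\substack{B\subseteq M\\|B|\le d/2}}\Big(a_{|B|}\,\Delta_Bh(x)+b_{|B|}\,\Delta_Bh(y)\Big),\tag{7}$$

where

$$a_j=\sum_{j\le r\le d/2}(-1)^{d-r}\binom{d-j}{r-j},\qquad b_j=\sum_{j\le r<d/2}(-1)^r\binom{d-j}{r-j}.$$

These coefficients depend only on $d$ and $j$, and $|a_j|,|b_j|\le2^{d-j}$.

We next express the condition $B\subseteq M$ as an inner product. Consider the two orthonormal bases of $\mathbb R^2$ given by

$$u_0=(1,0),\quad v_0=(0,1)\qquad\text{and}\qquad u_1=\tfrac1{\sqrt2}(1,1),\quad v_1=\tfrac1{\sqrt2}(1,-1).$$

For $c\ne c'$ we have $\langle u_c,u_{c'}\rangle=\langle v_c,u_{c'}\rangle=1/\sqrt2$. Let $e_B(x)$ be the tensor product whose $i$th factor is $v_{x_i}$ for $i\in B$ and $u_{x_i}$ for $i\notin B$. For fixed $x$, the vectors $e_B(x)$ with $B\subseteq[n]$ are orthonormal. When $|x\oplus y|=d$, multiplying over the coordinates gives

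$$\langle e_B(x),e_\emptyset(y)\rangle=\begin{cases}2^{-d/2}&\text{if }B\subseteq x\oplus y,\\0&\text{otherwise.}\end{cases}\tag{8}$$

Define

$$\Phi(x)=2^{d/2}\sum_{|B|\le d/2}a_{|B|}\Delta_Bh(x)\,e_B(x),\qquad\Psi(y)=2^{d/2}\sum_{|B|\le d/2}b_{|B|}\Delta_Bh(y)\,e_B(y),$$

where $B$ now ranges over subsets of $[n]$. By (7) and (8), whenever $|x\oplus y|=d$,

$$A_d(x,y)=\langle\Phi(x),e_\emptyset(y)\rangle+\langle e_\emptyset(x),\Psi(y)\rangle.\tag{9}$$

The sum $\sum_{|B|=j}(\Delta_Bh(x))^2$ is the squared length of a row of $A_j$, so it is at most $\|A_j\|^2$. Orthonormality and Lemma 3.7 give

$$\|\Phi(x)\|^2\le2^d\sum_{j\le d/2}4^{d-j}e^{2d}(6\kappa)^{2j}=(8e^2)^d\sum_{j\le d/2}(3\kappa)^{2j}\le\tfrac98(24e^2\kappa)^d.$$

The same bound holds for $\|\Psi(y)\|^2$.

For any matrix $A$ and any families of vectors $(\xi_x)$ and $(\eta_y)$, working coordinate by coordinate and then applying Cauchy–Schwarz shows that

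$$\Big|\sum_{x,y\in S}A(x,y)\langle\xi_x,\eta_y\rangle\Big|\le\|A\|\Big(\sum_{x\in S}\|\xi_x\|^2\Big)^{1/2}\Big(\sum_{y\in S}\|\eta_y\|^2\Big)^{1/2}.$$

Since $A_d(x,y)=0$ unless $|x\oplus y|=d$, we may substitute (9) for one factor of $A_d(x,y)^2$ at every pair. Applying the last inequality to each of the two resulting sums, we obtain

$$\sum_{x,y\in S}A_d(x,y)^2\le2\,(6e\kappa)^d\sqrt{\tfrac98}\,(24e^2\kappa)^{d/2}\,|S|\le2.2\,\big(218\,\kappa^{3/2}\big)^d|S|\le\big(500\,\kappa^{3/2}\big)^d|S|.\qquad\square$$

## 4 Tree Size & Lower Bounds

Corollary 1.2 follows from Theorem 1.1 by the argument of [9, 14].

*Proof of Corollary 1.2.* Let $p=2^{-26}/k$. Theorem 1.1 gives $\Pr[D(f|_\rho)\ge t]\le4^{-t}$, and so $\mathbf E[2^{D(f|_\rho)}]\le2$. The set $L$ of unset variables has size at least $\lfloor pn\rfloor$ with probability at least $1/2$. Hence there is such a set $L$ for which the conditional expectation of $2^{D(f|_\rho)}$ is at most $4$.

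Query every variable outside $L$, and finish each branch with a tree of minimum depth. The number of leaves is at most $4\cdot2^{n-\lfloor pn\rfloor}\le8\cdot2^{n-pn}$. □

The dependence on $k$ in Theorem 1.1 cannot be improved. The parity of $k$ variables has degree $k$ and remains nonconstant with probability $1-(1-p)^k$. Letting $p\to0$ shows that its criticality is at least $k$.

It remains to separate criticality from degree-criticality. We take a function whose depth is much larger than its degree and confine it to a small subcube. The subcube is small enough to suppress the probability of large degree, but not the probability of large depth.

*Proof of Theorem 1.3.* We start from an example of Nisan and Szegedy [12]. The not-all-equal function of three bits is $a+b+c-ab-bc-ca$. For $r\ge2$, let $g$ be the complete ternary tree of depth $r$ with this function at every node. Then $g$ has $m=3^r$ variables and degree at most $2^r$. It is $0$ at the all-zero input and $1$ at every input of weight one, so $D(g)=m$.

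Let $w=\lfloor(3/2)^r\rfloor\ge2$. For $z\in\{0,1\}^m$ and $y_1,\dots,y_m\in\{0,1\}^w$, define

$$f(z,y)=z_1z_2\cdots z_m\cdot g\big(\mathrm{Parity}(y_1),\dots,\mathrm{Parity}(y_m)\big).$$

This function has $n=m(w+1)$ variables. Its degree is at most $m+2^rw\le2m$, and $\mathbf E[f]\le2^{-m}$.

We first bound its degree-criticality. By the binomial theorem, $\binom{2m}j(2/5)^j\le(7/5)^{2m}\le2^m$. Lemma 3.5 therefore gives, for every $j\ge1$,

$$\Pr[\deg(f|_\rho)=j]\le\binom{2m}j(4p)^j2^{-m}\le(10p)^j.$$

For $p\le1/20$ and $t\ge1$, summing over $j\ge t$ gives $\Pr[\deg(f|_\rho)\ge t]\le2(10p)^t\le(20p)^t$. For larger $p$ this bound is trivial. So the degree-criticality is at most $20$.

Now take $p=1/w\le1/2$. With probability at least $4^{-m}$, the restriction sets every $z_i$ to $1$. Independently, with probability at least $(1-1/e)^m\ge2^{-m}$, it leaves a variable unset in every block $y_i$. When both events occur, $f|_\rho$ can be further restricted to a copy of $g$ with some inputs negated, and so $D(f|_\rho)\ge m$.

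If $f$ has criticality $\lambda$, it follows that $(\lambda/w)^m\ge8^{-m}$, or $\lambda\ge w/8$. Finally, $n=\Theta((9/2)^r)$ and $(3/2)^4>9/2$, so $w=\Omega(n^{1/4})$. □
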